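# K-theory of affine Grassmannians and twisted Langlands duality

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We prove a quantum form of the geometric Satake equivalence, over the integers and for every semisimple group. Let $G$ be a simply connected semisimple complex group, $\mathrm{Gr}$ the affine Grassmannian of its adjoint quotient, and $\check G$ the dual of that quotient. Mirković and Vilonen [MV] identified the representations of $\check G$ over a ring with the equivariant perverse sheaves on $\mathrm{Gr}$. We replace perverse sheaves by K-theoretic correspondences, equivariant also for loop rotation, and compute the resulting tensor category.

In general the answer involves a group larger than $\check G$. It is the simply laced group $H$ with a pinned automorphism $\sigma$ such that $H^\sigma=\check G$:

| $G$ | $A,D,E$ | $B_n$ | $C_n$ | $F_4$ | $G_2$ |
|---|---|---|---|---|---|
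| $H$ | same, $\sigma=1$ | $A_{2n-1}$ | $D_{n+1}$ | $E_6$ | $D_4$ |

Theorem 3.1 identifies the convolution category with the tilting vector bundles on the quantization of the twisted adjoint quotient $H\sigma/H$. No prime is inverted and no root of unity is excluded. The representations of $\check G$ are the vector bundles on a single orbit in this family, the orbit of $\sigma$ at $q=1$. The theorem also treats non-simply-laced $H$, which correspond to twisted loop groups. The twisted type $A_{2n}^{(2)}$ is not covered, and we neither use nor reprove the statement of [MV] about perverse sheaves.

An equivalence of this kind, with the quantum group of $\check G$ itself, was conjectured by Cautis and Kamnitzer [CK], who proved it for $SL_n$ and generic $q$. A derived version is conjectured in [Eb]. Eberhardt and Eteve [EE] described the geometric side by Soergel bimodules, and Proposition 2.1 is a form of their result. Vu [Vu] related the principal block of the untwisted dual side, at complex roots of unity, to Soergel bimodules. Our principal concern is the non-simply-laced case, where Proposition 7.2 shows that $\check G$ cannot serve. That folding should enter is suggested by [FT] and [Ta].

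As in [BF], we embed both categories in bimodules, using a Whittaker functor on the dual side. Three ingredients make this work in the twisted and integral setting. First, Proposition 2.5 recognizes the bimodules of geometric origin. Secondly, Theorem 4.4 is a vanishing theorem valid in all characteristics. Thirdly, section 5 constructs an integral Whittaker functor for the twisted quantum group, with an explicit action of the Weyl group. The proof is completed in section 6, and section 7 treats arbitrary rings and returns to $\check G$.

## 2. The Convolution Category

Let $H$ be simply connected and semisimple, with weight lattice $P$, root lattice $Q$ and simple roots $\alpha_i$, $i\in I$. Short roots have square length $2$, and $d_i=(\alpha_i,\alpha_i)/2$. Let $\sigma$ be a diagram automorphism none of whose orbits contains an edge. Fix a totally ordered set $J\subset I$ of orbit representatives, and put
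$$X=P^\sigma,\qquad \Lambda=P/(1-\sigma)P .$$
A bar denotes images in $\Lambda$, and the form pairs $\Lambda$ with $X$. The orbit sums $a_i$ of the $\alpha_i$, $i\in J$, are the simple roots of a root system $\Phi$ with weight lattice $X$ and Weyl group $W$. We extend $d_{a_i}=d_i$ to $\Phi$ by $W$-invariance. With $N_0=|P/Q|^2$, put
$$A=\mathbb Z[v^{\pm1/N_0}],\quad q=v^2,\quad q_a=q^{d_a},\quad q_i=q^{d_i},\quad R=A[X],\quad Z=R^W .$$
Let $\mathbb K$ and $\mathbb F$ be the fraction fields of $A$ and $R$. By Steinberg's theorem $R$ is free over $Z$. The group $\Lambda\rtimes W$ acts on $R$, with $\tau_\mu(e^\nu)=q^{(\mu,\nu)}e^\nu$.

Let $G$ be the simply connected group with root system $\Phi$. If $H$ is simply laced, consider the loop group $G(\mathbb C((t)))\rtimes\mathbb G_m$, where $\mathbb G_m$ has representation ring $A$ and rotates loops through $q$. In general, take the twisted loop group with real roots $e^aq_a^n$. Its maximal torus $T$ has representation ring $R$.

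Let $\mathcal G$ be the extension of this group by the diagram automorphisms $\Lambda/\bar Q$. Let $\mathcal I\subset\mathcal P$ be the Iwahori subgroup and the parahoric with Levi factor $G\times\mathbb G_m$, and put $\mathrm{Gr}=\mathcal G/\mathcal P$. For simply laced $H$ this is the Grassmannian of the introduction. Its $T$-fixed points are the $\mu\in\Lambda$, and $\mathrm{Gr}_\mu$ is the $\mathcal P$-orbit of $\mu$.

Smooth projective $\mathcal P$-varieties over $\mathrm{Gr}$ form a category, with
$$\operatorname{Hom}(Y,Y')=K^{\mathcal P}(Y\times_{\mathrm{Gr}}Y')$$
and composition of correspondences [CG, ch. 5]. The convolution is $Y*Y'=(\mathcal G\times_{\mathrm{Gr}}Y')\times^{\mathcal P}Y$. On morphisms it is the twisted external product.

A Bott–Samelson variety is one of the form $\mathcal P_{s_1}\times^{\mathcal I}\cdots\times^{\mathcal I}\mathcal P_{s_l}\times^{\mathcal I}\{\omega\}$, where the $\mathcal P_s$ are minimal parahorics and $\omega$ is an $\mathcal I$-fixed point. Let $\mathrm{Conv}$ be the category of direct summands of sums of the varieties $\mathcal P\times^{\mathcal I}Y$, with $Y$ Bott–Samelson. If $f:Y\to Y'$ satisfies $Rf_*\mathcal O=\mathcal O$, its graph makes $Y'$ a summand of $Y$. Hence $\mathrm{Conv}$ is monoidal and contains the closed orbits.

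The group $K^{\mathcal P}(Y)$ is a $Z$-bimodule. The left action is by the tautological bundles of $\mathcal G\to\mathrm{Gr}$, and the right action comes from equivariance. We have $K^T=K^{\mathcal P}\otimes_ZR$ [CG, 6.1.22].

A *lattice* is a $(Z,R)$-bimodule $B$, finitely generated and projective over $R$, such that $B\otimes_R\mathbb F=\bigoplus_{\mu\in\Lambda}B_\mu$ with $Z$ acting on $B_\mu$ through $\tau_\mu$. We also require $B$ to split according to the cosets of $\bar Q$. The *rank at $\mu$* is $\dim B_\mu$. Put
$$\Gamma_\mu B=B\cap B_\mu,\qquad B^\vee=\operatorname{Hom}_R(B,R),$$
and let $R_\mu$ be $R$ with $Z$ acting through $\tau_\mu$.

Choose any total order $\le$ on $\Lambda$ refining the Bruhat order, and define $\Gamma_{\le\mu}$ and $\Gamma_{<\mu}$ in the same way. Let $p_\mu\in R$ be the class of the point $\mu$ in its $\mathcal I$-orbit, which is an affine space. Up to a unit it is the product of the elements $e^aq_a^n-1$ attached to the affine reflections that lower $\mu$.

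**Proposition 2.1.** *a) For $Y$ Bott–Samelson, $S=K^T(Y)$ is a self-dual lattice, each $\Gamma_\mu S$ is an $R$-direct summand, and*
$$\Gamma_{\le\mu}S/\Gamma_{<\mu}S=p_\mu^{-1}\Gamma_\mu S.\tag{2.2}$$
*b) The functor $K^{\mathcal P}$ from $\mathrm{Conv}$ to $Z$-bimodules is monoidal and fully faithful.*

*Proof.* a) The torus has finitely many fixed points on $Y$. Perturbing a conjugate of loop rotation, we find a generic cocharacter for which $\mu$ is repelling. It gives an affine paving of $Y$ in which the fiber $Y_\mu$ is a closed union of cells. So $S$ is free, $K^T(Y_\mu)$ is a free summand, and the Euler pairing on $S$ is perfect. By localization, $S$ is a lattice and $\Gamma_\mu S=K^T(Y_\mu)$. Over the $\mathcal I$-orbit of $\mu$ the variety $Y$ is a product with fiber $Y_\mu$, which gives (2.2).

b) Monoidality is the Künneth formula for towers of flag bundles. By faithful flatness and passage to summands, it suffices to treat Bott–Samelson varieties $Y,Y'$. For these we must show that $K^T(Y\times_{\mathrm{Gr}}Y')$ is the space of $Z$-balanced $R$-bilinear forms on $K^T(Y)\times K^T(Y')$.

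Put $sY=\mathcal P_s\times^{\mathcal I}Y$, so that $K^T(sY)=K^T(Y)\otimes_{R^s}R$. For each of the pairs $(Y,sY')$ and $(sY,Y')$, the K-group in question is $K^{\mathcal P_s}(sY\times_{\mathrm{Gr}}sY')$. Push-forward along $\mathcal P_s/\mathcal I$ is a Frobenius form $R\to R^s$. It identifies both spaces of forms, compatibly, with the balanced $R^s$-bilinear forms $K^T(Y)\times K^T(Y')\to R^s$. So we may assume that $Y'$ is a point $\omega$, and then the claim is $K^T(Y_\omega)=\Gamma_\omega S$. ∎

We call summands of sums of the lattices in a) *Soergel lattices*. They inherit the two properties of $\Gamma_\mu$ stated there. Since $Z$ is a summand of $R$, a $Z$-bimodule $M$ comes from $\mathrm{Conv}$ if and only if $M\otimes_ZR$ is a Soergel lattice.

A prime $\mathfrak p\subset R$ is *horizontal* if $\mathfrak p\cap A=0$, and *vertical* otherwise. For horizontal $\mathfrak p$, let $W_{\mathfrak p}\subset\bar Q\rtimes W$ be its inertia group. It contains no nontrivial translation, so it is finite. Two points of $\operatorname{Spec}R$ with the same image in $\operatorname{Spec}Z$ are $W$-conjugate. Hence, for $\mu-\mu'\in\bar Q$,
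$$\tau_\mu|_Z\equiv\tau_{\mu'}|_Z \pmod{\mathfrak p}\iff\mu'\in W_{\mathfrak p}\mu.\tag{2.3}$$
Thus $B_{\mathfrak p}$ is a sum of *blocks*, indexed by $W_{\mathfrak p}$-orbits.

If $\mathfrak p$ has height one, then $W_{\mathfrak p}$ is trivial unless $\mathfrak p$ contains some $e^aq_a^n-1$. In that case it is generated by the corresponding reflection $s$. If $\mu'=s\mu\ne\mu$, then
$$\tau_\mu z-\tau_{\mu'}z\ \text{ is a uniformizer at }\mathfrak p\text{ for some }z\in Z.\tag{2.4}$$
Indeed, $\tau_\mu:Z\to R$ is étale at $\mathfrak p$, and $s$ acts on the conormal line by $-1$. The block is therefore a sum of localizations of $R_\mu$, of $R_{\mu'}$, and of
$$R_{\mu\mu'}=\{(r,r')\in R_\mu\oplus R_{\mu'}:r\equiv r'\bmod\mathfrak p\}.$$

We call $B$ *admissible* if, at every prime of height one, it is a sum of modules $R_{\mu\mu'}$ and of modules $R_\mu$ with $p_\mu\notin\mathfrak p$. Equivalently, $B$ splits completely at vertical primes of height one, and the larger point of a two-point block never splits off. Soergel lattices are admissible by (2.2).

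**Proposition 2.5.** *Let $B$ be an admissible lattice. Suppose that all $\Gamma_\mu B$ and $\Gamma_\mu B^\vee$ are projective, and are direct summands of $B$ and $B^\vee$ at every prime of height two. Then $B$ is a Soergel lattice.*

*Proof.* For admissible $S$ and $B$, let $\mathcal H_{\le\mu}$ be the module of morphisms $S\to B$ whose components above $\mu$ vanish. It is reflexive. Inspection of the summands allowed by admissibility shows that
$$\mathcal H_{\le\mu}/\mathcal H_{<\mu}=p_\mu^{-1}\,\Gamma_\mu S^\vee\otimes\Gamma_\mu B\tag{2.6}$$
at all primes of height one.

Let $S$ be Soergel. We prove (2.6) globally by induction on $\mu$, and it suffices to show that the left side is reflexive. By induction $\mathcal H_{<\mu}$ is projective. So the left side, which is torsion-free, has depth at least two at primes of height at least three.

At a prime of height two, filter $S^\vee\otimes B$ by the $\Gamma_{\le\nu}S^\vee\otimes B$. By (2.2), induction and the hypothesis, the graded pieces of $\mathcal H_{<\mu}$ are summands of the graded pieces of this filtration. Hence $\mathcal H_{<\mu}$ is locally a summand of $S^\vee\otimes B$, and so of $\mathcal H_{\le\mu}$. This proves (2.6). The same argument applies to $B^\vee$.

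Now let $f$ be an endomorphism of $B$ whose highest nonzero component is $f_\mu$. By (2.6) in height one,
$$f_\mu=p_\mu^{-1}\sum_j\beta_j\otimes b_j,\qquad\beta_j\in\Gamma_\mu B^\vee,\ b_j\in\Gamma_\mu B .$$
Let $S$ be any Soergel lattice supported on the closure of $\mathcal I\mu$ and of rank one at $\mu$. By (2.2), $\Gamma_\mu S$ and $\Gamma_\mu S^\vee$ have generators $\iota$ and $\pi$ with $\pi(\iota)=p_\mu$.

By (2.6) there are maps $S\to B$ and $B\to S$ with $\mu$-components $p_\mu^{-1}\pi\otimes b_j$ and $p_\mu^{-1}\beta_j\otimes\iota$. Subtracting their composites from $f$ removes $f_\mu$. By induction, the identity of $B$ factors through a sum of such $S$. ∎

**Lemma 2.7.** *For each dominant $\lambda\in\Lambda$, let $C_\lambda\in\mathrm{Conv}$ be supported on $\overline{\mathrm{Gr}}_\lambda$ and of rank one at $\lambda$. Then every object $M$ is a summand of a sum of $C_\lambda$, with $\lambda$ in the closure of its support.*

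*Proof.* Let $f\in\operatorname{End}M$, let $\lambda$ be maximal with $f_\lambda\ne0$, and let $\mu\in W\lambda$ be the point whose $\mathcal I$-orbit is open. Choose the total order so that $f_\mu$ is the highest component. The preceding argument, with $S=C_\lambda\otimes_ZR$, gives $f_\mu=\sum r_j(g_j)_\mu$, where $r_j\in R$ and the $g_j\in\operatorname{End}M$ factor through $C_\lambda$.

These components are invariant under the stabilizer $W_\mu$. Applying a linear retraction $R\to R^{W_\mu}$, we may assume $r_j\in R^{W_\mu}=K^{\mathcal P}(\mathrm{Gr}_\lambda)$.

By the preceding proof, $C_\lambda$ is a summand of a variety $Y$ lying over $\overline{\mathrm{Gr}}_\lambda$. The class $r_j\cdot[\text{diagonal}]$ over the open orbit extends to $Y\times_{\mathrm{Gr}}Y$. So $r_j$ is the $\mu$-component of an endomorphism of $C_\lambda$, and can be absorbed in $g_j$. Subtract and use induction. ∎

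## 3. The Twisted Quantum Group

Let $U$ be Lusztig's quantum group of $H$ over $A$, with
$$\Delta E_i=E_i\otimes1+K_{\alpha_i}\otimes E_i,\qquad\Delta F_i=F_i\otimes K_{-\alpha_i}+1\otimes F_i .$$
Its modules are taken to be $P$-graded and integrable. We write $V(\lambda)$ for the Weyl module, and $V_{[\mu]}=\bigoplus_{\bar\nu=\mu}V_\nu$.

A module $V$, free of finite rank over $A$, is *good* if $V^*$ has a Weyl filtration. It is *tilting* if both $V$ and $V^*$ are good. Good modules are stable under tensor product and restriction to Levi subalgebras. For each dominant $\lambda$ there is a tilting module with highest weight $\lambda$, of multiplicity one. See [Lu, ch. 27, 29] and [Ro, §4].

Let $\sigma^*L$ denote $L$ with $u$ acting by $\sigma(u)$. Let $\mathcal O$ be Lusztig's integral coordinate coalgebra, with the action of $U$ for which the matrix coefficient maps $(\sigma^*L)^*\otimes L\to\mathcal O$ are equivariant. It has a Peter–Weyl filtration with quotients $(\sigma^*V(\lambda))^*\otimes V(-w_0\lambda)^*$ [Lu, 29.3].

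With the braided product, $\mathcal O$ is the twisted reflection equation algebra; compare [DM]. Since $\sigma^*$ is braided, $\mathcal O$ is a commutative algebra in the Drinfeld center, as it is for $\sigma=1$. So equivariant $\mathcal O$-modules form a monoidal category, and $V\mapsto V\otimes\mathcal O$ is monoidal [BBJ, CK]. Let $\mathrm{HC}$ consist of the summands of the modules $V\otimes\mathcal O$ with $V$ tilting.

**Theorem 3.1.** *There is an equivalence of $A$-linear monoidal categories*
$$\mathrm{HC}\ \cong\ \mathrm{Conv}.$$
*The image of $V\otimes\mathcal O$ has rank $\operatorname{rk}V_{[\mu]}$ at $\mu$. If $\lambda$ and $\bar\lambda$ are both minuscule, the image of $V(\lambda)\otimes\mathcal O$ is the orbit $\mathrm{Gr}_{\bar\lambda}$.*

We study $\mathrm{HC}$ through its action on modules over a twisted Drinfeld double. Over $\mathbb K$, the double is the tensor product of the two Borel halves $\langle E_i,K_\nu\rangle$ and $\langle F_i,K'_\nu\rangle$, $\nu\in P$. One of the two Hopf pairings in its multiplication is twisted by $\sigma$. The cross relations are
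$$K'_\nu E_i=v^{(\nu,\alpha_i)}E_iK'_\nu,\quad K_\nu F_j=v^{-(\nu,\sigma\alpha_j)}F_jK_\nu,\quad K_\nu K'_\eta=v^{(\nu,\sigma\eta-\eta)}K'_\eta K_\nu,$$
$$[E_i,F_j]=(\delta_{i,\sigma j}K_{\alpha_i}-\delta_{ij}K'_{-\alpha_j})/(v^{d_i}-v^{-d_i}).$$
If $L$ is a $U$-module and $N$ is a module over the double, the coproducts of the two halves make $L\otimes N$ a module over the double. Here $K'_\nu$ acts on $L$ as $K_\nu$.

Write the inverse of the quasi-R-matrix as $\sum b^-\otimes b$, where $b$ runs through a homogeneous $A$-basis of $U^+$. Let $\mathcal M$ be the first of the following maps followed by the second:
$$x\otimes y\mapsto\sum b^-x\otimes K_{\mathrm{wt}(b^-x)}by,\qquad x\otimes y\mapsto\sum\sigma(b)x\otimes K'_{\sigma^{-1}\mathrm{wt}(\sigma(b)x)}b^-y.\tag{3.2}$$
The computation in [Lu, 4.1.2] treats the two terms of $[E_i,F_j]$ separately, so it applies here. The first map carries the action on $L\otimes N$ to the action by $E_i\otimes K_{\alpha_i}+1\otimes E_i$ and $F_{\sigma j}\otimes1+K_{-\sigma\alpha_j}\otimes F_j$. The second carries this to the action on $\sigma^*L\otimes N$.

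Thus $\mathcal M:L\otimes N\to\sigma^*L\otimes N$ is a module map. Its matrix coefficients define a module map $\mathcal O\otimes N\to N$. A morphism $V\to V'\otimes\mathcal O$ therefore gives a natural transformation $V\otimes N\to V'\otimes N$. By the hexagon identities this respects composition and tensor product.

Put $f_j=(v^{d_j}-v^{-d_j})F_jK'_{\alpha_j}$ and $k_\nu=K_{\sigma\nu}K'_\nu$. We give $E_i$, $f_j$, $k_\nu$ the degrees $\alpha_i$, $-\alpha_j$, $\sigma\nu-\nu$. For homogeneous $h$ in the algebra they generate,
$$\begin{gathered}k_\nu h=v^{(\nu+\sigma\nu,\deg h)}hk_\nu,\qquad k_\nu k_\eta=v^{(\nu,\sigma\eta-\eta)}k_{\nu+\eta},\\ E_if_j-v^{-(\alpha_i,\alpha_j)}f_jE_i=\delta_{i,\sigma j}k_{\alpha_j}-\delta_{ij},\\ \Delta f_j=f_j\otimes1+K_{\alpha_j}\otimes f_j,\qquad\Delta k_\nu=K_{\nu+\sigma\nu}\otimes k_\nu.\end{gathered}\tag{3.3}$$

The $b^-$ span the integral form dual to $U^+$, which is a subalgebra of $U^-$ stable under the coproduct. So the elements $b^-K'_{\deg b}k_\nu$ are an $A$-basis of a ring $\mathcal B$. Let $\mathcal D$ be the ring generated by $\mathcal B$ and $U^+$. It satisfies $\Delta\mathcal D\subset U\otimes\mathcal D$, and by (3.2) it contains the image of $\mathcal O$.

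From now on a *module* is a $P$-graded $\mathcal D$-module. Let $e^\nu\in R$ act in degree $\mu$ by $q^{-(\nu,\mu-\rho)}k_\nu$, where $\rho$ is half the sum of the positive roots of $H$. This action commutes with $\mathcal D$ and with the functors $V\otimes-$.

## 4. Verma Modules

A homogeneous vector is *singular* if it is killed by all $E_i^{(n)}$, $n>0$. We write $\operatorname{Sing}_\mu$ for the singular vectors of degree $\mu$. The universal Verma module $M_\mu=\mathcal B\mathbf m_\mu$ is free over $\mathcal B$ on a singular vector of degree $\mu$. Its *top* is the span of the $k_\nu\mathbf m_\mu$. Each of its graded pieces is free of finite rank over $R$, and up to isomorphism it depends only on $\bar\mu$.

The module $V\otimes M_\mu$ is free over $\mathcal B$ on $V\otimes\mathbf m_\mu$. Filtering $V$ by decreasing height gives it a *Verma flag*, with quotients $V_\nu\otimes M_{\mu+\nu}$.

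**Lemma 4.1.** *a) The map $u\mapsto u\mathbf m_0$ identifies $M_0$ with $\bigoplus_\nu(U^+1_\nu)^*$, the matrix coefficients of graded $U^+$-modules, with the twisted conjugation action. In particular $M_0$ is stable under $U^+$.*

*b) Over any field which is an $A$-algebra, $(V\otimes\mathcal O)^U\to V\otimes M_0$ is injective.*

*c) Suppose that all singular vectors of $M_\mu\otimes\mathsf k(\mathfrak p)$ lie in the top. Then $V\otimes M_{\mu,\mathfrak p}$ is a coinduced $U^+$-module for all $V$. The hypothesis holds for $\mathfrak p=0$ and for vertical primes of height one.*

*Proof.* a) For $x$ of weight $\nu$, (3.2) sends $\xi\otimes x$ to
$$\sum_b\xi(\sigma(b)x)\,b^-K'_{\deg b}k_{\sigma^{-1}\nu}\mathbf m_0,$$
up to a unit in each term. This is restriction to $U^+1_\nu$ followed by an isomorphism. The map is $U^+$-linear because $\mathbf m_0$ is singular. Restriction is onto over $\mathbb K$, since every finite-dimensional graded $U^+$-module is a subquotient of a $U$-module.

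b) Take the leading term of an invariant in the Peter–Weyl filtration, at a maximal $\lambda$. It is a nonzero homomorphism out of $V(-w_0\lambda)$, so it is nonzero on the generator. Since $U^+1_{w_0\lambda}$ maps onto $V(\lambda)$, this value is detected by restriction to $U^+1_{w_0\lambda}$. The other terms restrict to zero there.

c) Projection to the top defines a map from $M_\mu$ to the module coinduced from its top. In each degree it is a square matrix over $R$. By hypothesis it is injective over $\mathsf k(\mathfrak p)$, hence invertible at $\mathfrak p$. Tensoring with $V$ preserves coinduced modules.

Finally, filter the module in a) by the height of $\nu$. The quotients are cofree. So over any field which is an $A$-algebra, all singular vectors of $M_0$ lie in the top. This gives the last assertion. ∎

Fix $i\in J$. Number its orbit $1,\dots,m$, with $\sigma j=j+1$ and $i=m$. Put
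$$\mathbf f_i=\sum_{j=1}^mf_jk_{\alpha_{j-1}}\cdots k_{\alpha_1},$$
an element of degree $-\alpha_1$. By (3.3) it preserves the kernel of every $E_j$ with $j\neq1$, and
$$E_1\mathbf f_i-q_i^{-1}\mathbf f_iE_1=k_{\alpha_m}\cdots k_{\alpha_1}-1 .$$
The product on the right acts in degree $\mu$ as $q_i^{-1}\tau_\mu(e^{a_i})$. Summing a geometric series, we obtain over any $R$-field containing $\mathbb K$:
$$y\in\operatorname{Sing}_\mu,\quad\tau_\mu(e^{a_i})=q_i^n,\quad n\ge0\quad\Longrightarrow\quad\mathbf f_i^ny\text{ is singular}.\tag{4.2}$$

An invariant $z\in\mathcal O^U$ acts on $M_0$ by an element $\bar z\in R$, and on $M_\mu$ by $\tau_\mu\bar z$. By (4.2), $\bar z\equiv s_i\bar z$ modulo every $e^{a_i}-q_i^n$, so $\bar z\in Z$. For dominant $\lambda\in X$, the twisted quantum trace of $V(\lambda)$ gives a unit times $e^\lambda$, plus lower terms. With Lemma 4.1b) this shows:
$$\mathcal O^U=Z,\ \text{ and }Z\text{ acts on }M_\mu\text{ through }\tau_\mu.\tag{4.3}$$
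In particular, by (2.3), for horizontal $\mathfrak p$ the degrees of singular vectors of $M_\mu\otimes\mathsf k(\mathfrak p)$ map into $W_{\mathfrak p}\bar\mu$.

**Theorem 4.4.** *If $V$ is good and $\mu\in P$ is dominant, then $\mathrm H^n(U^+,V\otimes M_0)_\mu=0$ for $n>0$. Hence $\operatorname{Sing}_\mu(V\otimes M_0)$ is projective over $R$ and commutes with base change. The same holds for every $\sigma$-stable Levi subalgebra.*

The proof adapts the theory of excellent filtrations of Polo, Mathieu and van der Kallen [vdK]. It uses canonical bases, as in [Jo].

*Proof.* The degree $\mu$ part of the normalized bar complex is a bounded complex of finite free $R$-modules. So it suffices to prove the vanishing after tensoring over $A$ with an arbitrary residue field $\mathsf k$.

Let $\mathcal C$ be the category of finite-dimensional graded $U^+_{\mathsf k}$-modules. For $\nu\in P$, with dominant conjugate $\nu^+$, let $D_\nu\subset V(\nu^+)$ be the Demazure module generated by the extremal vector of weight $\nu$. It is spanned by a part of the canonical basis, the Demazure crystal [Ka].

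*For $\lambda,\mu$ dominant, $D_\nu\otimes\mathsf k_\mu$ and $V(\lambda)\otimes D_\nu$ are filtered by Demazure modules.* Over $A$, these are subspaces of $V(\nu^+)\otimes V(\mu)$ and $V(\lambda)\otimes V(\nu^+)$. They are stable under Lusztig's involution, because the quasi-R-matrix lies in $U^-\otimes U^+$. So they are spanned by parts of the canonical bases [Lu, 27.3].

These parts are disjoint unions of Demazure crystals. In the first case this is the theorem of [LLM, Jo]. In the second case it follows by induction from dominant $\nu$, since saturation under a lowering operator commutes with tensoring a Demazure crystal by a full crystal. The based Weyl filtration of [Lu, 27.1] now induces the required filtrations.

*$\mathcal C$ is a union of highest weight categories with standard objects $D_\nu$.* Order $P$ by norm, and for equal norms by decreasing height, and refine this to a total order $\prec$. Then $\nu$ is the largest weight of $D_\nu$.

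For large $\lambda$, the module $V(\lambda)\otimes\mathsf k_{\nu-w_0\lambda}$ is cyclic, and agrees with the projective module $U^+1_\nu$ in any prescribed finite set of weights. The top quotient of its Demazure filtration is $D_\nu$. The other quotients $D_\eta$ have $|\eta|>|\nu|$. Indeed, $V(\lambda)\otimes V(\nu-w_0\lambda)$ is generated by one vector of weight $\nu$, so it contains $V(\eta^+)$ at most $\operatorname{rk}V(\eta^+)_\nu$ times.

It follows that $\operatorname{Ext}^1(D_\nu,D_\eta)=0$ for $\eta\preceq\nu$. So the filtration can be arranged with the larger indices at the bottom. Truncating it gives the projective covers in each $\mathcal C_{\preceq\zeta}$, with their standard filtrations.

Let $\nabla_\nu$ be the costandard objects. Then $\operatorname{Ext}^{>0}(D_\eta,\nabla_\nu)=0$, and the coalgebra of $\mathcal C$ is filtered by the $D_\nu^*\otimes\nabla_\nu$. By Lemma 4.1a), $M_0$ is filtered by the $(\sigma^*D_\nu)^*\otimes\nabla_\nu$. The R-matrix commutes $V^*$ with $U^+$-modules, so
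$$\operatorname{Ext}^n\big(\mathsf k_\mu,V\otimes(\sigma^*D_\nu)^*\otimes\nabla_\nu\big)=\operatorname{Ext}^n(V^*\otimes\sigma^*D_\nu\otimes\mathsf k_\mu,\nabla_\nu).$$
This vanishes for $n>0$, because the first argument is filtered by Demazure modules. The argument applies without change to a Levi subalgebra with the same lattice $P$. ∎

## 5. The Fiber Functor

We now construct a twisted and integral version of the quantum Whittaker reduction of [Et, Se].

For $\nu\in P$, let $\nu^\circ\in X$ be the element with $(\nu^\circ,\alpha_i)=(\nu,\alpha_i)$ for $i\in J$. For $i\in J$, define $\gamma_i\in X$ by letting $(\gamma_i,\alpha_j)$, $j\in J$, equal $(\alpha_i,\alpha_j)$, $d_i$ or $0$ according as $j>i$, $j=i$ or $j<i$. Define a bilinear form $c:P\times P\to\frac1{N_0}\mathbb Z$ by
$$c(\alpha_i,\cdot)=(\gamma_i,\cdot)\quad(i\in J),\qquad c(\sigma\nu-\nu,\cdot)=(\sigma\nu-\nu^\circ,\cdot).$$
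On these generators one checks that $c(\lambda,\mu)+c(\mu,\lambda)=(\lambda,\mu)$.

There are $A$-linear maps $\psi_\mu:\mathcal B\to R$ with $\psi_\mu(hh')=\psi_{\mu+\deg h'}(h)\psi_\mu(h')$ and
$$\psi_\mu(f_i)=v^{(\gamma_i,\mu)}e^{\gamma_i}\ \ (i\in J),\qquad\psi_\mu(f_j)=0\ \ (j\notin J),$$
$$\psi_\mu(k_\nu)=v^{(\nu,\nu-\sigma\nu-2\rho)+(\sigma\nu+\nu^\circ,\mu)}e^{\nu^\circ}.$$
The relations involving $k_\nu$ are checked directly from (3.3). For $i<j$ in $J$ we have $\psi_\mu(f_if_j)=v^{-(\alpha_i,\alpha_j)}\psi_\mu(f_jf_i)$. So on the $f_i$ this is the Feigin homomorphism [Be]. Up to units it is the pairing with ordered products of divided powers $E_i^{(n)}$, and so it is integral on $\mathcal B$. On generators we also find
$$\psi_{\mu+\lambda}(h)=v^{c(\deg h,\lambda)}\tau_\lambda\psi_\mu(h).\tag{5.1}$$

For a module $N$, let $\mathbb V(N)$ be its quotient by the $R$-span of the elements $hy-\psi_{\deg y}(h)y$. Write $\langle y\rangle$ for the class of $y$. Then $\mathbb V(M_\mu)=R_\mu$, and $\mathbb V$ is exact on Verma flags. So
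$$B(V)=\mathbb V(V\otimes M_0)=V\otimes_AR$$
is a lattice of rank $\operatorname{rk}V_{[\mu]}$ at $\mu$. It is functorial for morphisms of $\mathrm{HC}$.

For $x\in V_\lambda$, $r\in R$ and $y\in N$ of degree $\mu$, put
$$(xr)\star y=v^{-c(\lambda,\mu)}\tau_\mu(r)\langle x\otimes y\rangle\in\mathbb V(V\otimes N).$$
Suppose $y$ is singular, and let $w[y]\in V\otimes N$ be the image of $w\in V\otimes M_0$ under $\mathbf m_0\mapsto y$. Then (5.1) gives
$$\langle w\rangle\star y=v^{-c(\deg w,\mu)}\langle w[y]\rangle.\tag{5.2}$$
In particular $\xi\mapsto\xi\star y$ commutes with morphisms of $\mathrm{HC}$. For arbitrary $y$, the coproducts in (3.3) give
$$x\star k_\nu y=\psi_\mu(k_\nu)\,x\star y,\qquad x\star f_jy=\psi_\mu(f_j)\,x\star y-v^{-c(\alpha_j,\mu)}(\tilde f_jx)\star y,\tag{5.3}$$
where $\tilde f_jx=v^{-c(\alpha_j,\lambda)}f_jx$.

Fix $i\in J$ as in section 4. The element $\psi_\mu(\mathbf f_i)$ is a unit. Put $y'=\psi_\mu(\mathbf f_i)^{-1}\mathbf f_iy$, so that $\langle y'\rangle=\langle y\rangle$, and let $y^{(n)}$ be the $n$-th iterate. By (5.1) and (5.3),
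$$\xi\star y'=\big((1-\Xi)\tau_{-\alpha_i}\xi\big)\star y,\qquad\Xi=\sum_{j=1}^mu_j\tilde f_je^{\eta_j}.$$
Here the $u_j$ are powers of $v$, and $\eta_j=-\gamma_i-(\alpha_j+\dots+\alpha_{m-1})^\circ$. Since $(\eta_j,\alpha_i)=-d_i$, we have $\tau_{-\alpha_i}\Xi=q_i\Xi\tau_{-\alpha_i}$.

On the orbit of $i$, $c(\alpha_j,\alpha_l)$ equals $d_i$ for $l\le j$ and $-d_i$ for $l>j$. So $\tilde f_j\tilde f_l=q_i\tilde f_l\tilde f_j$ for $l<j$. By the $q$-multinomial theorem, $\Xi^n/\prod_{l=1}^n(1-q_i^l)$ is an $R$-combination of products of divided powers of the $F_j$ and of weight operators. Hence
$$s_i=\sum_{n\ge0}\frac{\prod_{l=0}^{n-1}(e^{a_i}-q_i^l)}{\prod_{l=1}^n(1-q_i^l)}\,\Xi^n\circ(1\otimes s_i)$$
is a semilinear automorphism of $V\otimes R$. By the $q$-binomial theorem it is congruent to $((1-\Xi)\tau_{-\alpha_i})^n$ modulo $e^{a_i}-q_i^n$, for every $n\ge0$. Therefore
$$\xi\star y^{(n)}=(s_i\xi)\star y\qquad\text{whenever }\tau_\mu(e^{a_i})=q_i^n\text{ in the ring of scalars}.\tag{5.4}$$
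Taking $y=\mathbf m_0$ and all $n$, we see from (4.2) that $s_i$ commutes with morphisms of $\mathrm{HC}$, and in particular with $Z$. Let $\kappa(V)\subset B(V)$ be the $Z$-bimodule of vectors fixed by all $s_i$.

Call a point $R\to\overline{\mathbb K}$ *integral* if every $e^a$ maps into $q_a^{\mathbb Z}$. Integral points are dense in $\operatorname{Spec}R$, and in each divisor $e^a=q_a^n$.

**Lemma 5.5.** *Let $\mathsf k$ be the field of an integral point, or the residue field of a horizontal prime of height one. Let $y\in M_\mu\otimes\mathsf k$ be a nonzero singular vector, and write $\langle y\rangle=r\langle\mathbf m_\mu\rangle$. Then $r\ne0$, and $\xi\star y=r\,\xi\star\mathbf m_\mu$ for all $\xi\in\kappa(V)$.*

*Proof.* At an integral point, apply the steps $y\mapsto y^{(n)}$ of (4.2), with $n>0$, as long as possible. This ends with a singular vector of antidominant shifted weight. By (4.3) it generates a simple submodule.

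The module $M_\mu\otimes\mathsf k$ is free of rank one over a Noetherian domain, generated by the $f_j$ and by the $k_\nu$ with $\nu$ in a complement of $X$. So any two nonzero submodules meet. Hence the vectors reached from $y$ and from $\mathbf m_\mu$ differ by a nonzero scalar and some $k_\nu$. Both claims follow from (5.3) and (5.4).

At a prime of height one, either $y$ lies in the top and (5.3) applies, or $W_{\mathfrak p}\ne1$. In the second case, spread $y$ out over the divisor and specialize to integral points. ∎

**Proposition 5.6.** *The $s_i$ define an action of $W$, and $B(V)=\kappa(V)\otimes_ZR$.*

*Proof.* At a dominant regular integral point, two reduced words for the longest element of $W$ lead from $\mathbf m_0$ to two vectors in the top of the same simple submodule. These vectors have the same class. By (5.3), (5.4) and density, the two products of the $s_i$ agree. This gives the braid relations.

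The $q$-binomial theorem also shows that $s_i$ is the conjugate of $1\otimes s_i$ by $\prod_{l\ge0}(1-q_i^l\Xi)$, expanded in powers of the nilpotent operator $\Xi$. So $s_i^2=1$.

The case $n=0$ of the congruence above shows that the operators $(1-e^{a_i})^{-1}(1-s_i)$ preserve $B(V)$. Together with $R$ they generate $\operatorname{End}_Z(R)$ [HLS]. The last claim follows by Morita theory. ∎

**Theorem 5.7.** *The functor $\kappa$ from $\mathrm{HC}$ to $Z$-bimodules is monoidal.*

*Proof.* Let $N=V'\otimes M_\zeta$. Over $\mathbb F$ it is a sum of Verma modules, by Lemma 4.1c). So the rule $\xi\star\langle y\rangle=\xi\star y$, for singular $y$, defines a map
$$\kappa(V)\otimes_Z\mathbb V(N)_{\mathbb F}\to\mathbb V(V\otimes N)_{\mathbb F}.\tag{5.8}$$
It is natural in $V$ and $N$. It is associative by (5.2) and the bilinearity of $c$.

We check that (5.8) is integral at each prime $\mathfrak p$ of height one. This is clear on a sum of Verma modules. By Lemma 4.1c), it remains to treat a block at a horizontal prime. Such a block has a submodule $N'$ which is a sum of copies of $M_\mu$, and its quotient is a sum of copies of $M_{\mu'}$.

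Let $y_1$ lift a generator of the quotient. Choose $z$ as in (2.4), and put $\varpi=\tau_\mu z-\tau_{\mu'}z$. Then
$$y=(z-\tau_\mu z)y_1\text{ is singular},\qquad y_0=(z-\tau_{\mu'}z)y_1\in N',\qquad y_0-y=\varpi y_1 .$$
So $y_0$ is singular modulo $\varpi$. Lemma 5.5 gives
$$\xi\star\langle y_0\rangle\equiv\xi\star y_0\equiv\xi\star y=\xi\star\langle y\rangle\pmod\varpi.$$
Hence $\xi\star\langle y_1\rangle$ is integral.

For a Verma module the integral map is an isomorphism, by Proposition 5.6. Using the Verma flag we obtain $\kappa(V)\otimes_ZB(V')\cong B(V\otimes V')$.

It remains to see that $\xi\star\xi'$ is $W$-invariant for $\xi'\in\kappa(V')$. Let $\mathfrak p$ be a height one prime containing $e^{a_i}-q_i^n$, with $n$ large. At $\mathfrak p$, both $V'\otimes M_0$ and $V'\otimes M_{-n\alpha_1}$ are sums of Verma modules. So by Lemma 5.5, $\xi\star$ commutes with the map between them that $\mathbf m_0^{(n)}$ defines modulo $\mathfrak p$. With (5.4) and associativity this gives
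$$s_i(\xi\star\xi')\equiv(\xi\star\xi')\star\mathbf m_0^{(n)}\equiv\xi\star(\xi'\star\mathbf m_0^{(n)})\equiv\xi\star\xi'\pmod{\mathfrak p}.$$
This holds for infinitely many $\mathfrak p$, so it is an equality. ∎

## 6. The Equivalence

We first note that
$$y\mapsto\langle y\rangle\ \text{ is an isomorphism }\ \operatorname{Sing}_\mu(V\otimes M_0)\cong\Gamma_{\bar\mu}B(V).\tag{6.1}$$
Both sides are reflexive, and they agree over $\mathbb F$. They agree at vertical primes of height one, where $V\otimes M_0$ is a sum of Verma modules. At a horizontal prime of height one, Lemma 5.5 and the Verma flag show that a primitive singular vector has a primitive class.

**Proposition 6.2.** *If $V$ is tilting, then $B=B(V)$ is a Soergel lattice.*

*Proof.* We verify the hypotheses of Proposition 2.5. Throughout we use the action of $W$, which takes $B_\mu$ to $B_{w\mu}$.

*Admissibility.* At vertical primes of height one, $B$ splits. By $W$-symmetry it remains to consider $\mathfrak p\ni e^{a_i}-q_i^{-n}$ with $n\ge0$. Here $W_{\mathfrak p}\cdot0=\{0,n\bar\alpha_i\}$, so Lemma 4.1c) applies to $M_0$. Hence singular vectors of $V\otimes M_0$ modulo $\mathfrak p$ lift.

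A two-point block has the form $\{\mu,\ \mu'=\mu-l\bar\alpha_i\}$, with $l=(\mu,a_i)/d_i-n>0$. For $y$ singular of degree $\mu$, the vector $y^{(l)}$ is singular modulo $\mathfrak p$ and has the same class. So $\Gamma_\mu B\subset\Gamma_{\mu'}B+\mathfrak pB$ at $\mathfrak p$, and $R_\mu$ is not a summand. If $n>0$, then $\mu$ is the point separated from the origin by the wall, so it is the larger point. If $n=0$, symmetry under $s_i$ excludes $R_{\mu'}$ as well.

*Projectivity of $\Gamma_\mu B$.* We may take $\mu$ dominant, and apply (6.1) and Theorem 4.4.

*Splitting at a horizontal prime.* The orbit $W_{\mathfrak p}\mu$ lies on a sphere. So there is a regular linear form $\ell$ on $\Lambda$ whose strict maximum on the orbit is at $\mu$. The sublattice of $B$ supported on $\{\ell\ge\ell(\mu)\}$ is a direct summand. For dominant $\ell$ this holds because it equals $V_{\ell\ge\ell(\mu)}\otimes R$, and the general case follows by symmetry. One of its blocks at $\mathfrak p$ is $\Gamma_\mu B$.

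*Splitting at a vertical prime of height two.* At most one pair of roots $\pm a$ can satisfy $e^a\in q_a^{\mathbb Z}$ modulo $\mathfrak p$. By symmetry we may assume that no root other than $\pm a_i$ does, and that $(\mu,a_i)\ge0$.

Grade $\Lambda$ by a linear form, the *level*, which is zero on $\bar\alpha_i$ and positive on the other simple roots. The projections onto levels are regular at all height one primes inside $\mathfrak p$. So $B_{\mathfrak p}$ is the sum of its level parts, and the part of level $\ell$ is isomorphic to the subquotient $V_\ell\otimes R_{\mathfrak p}$.

Let $M^L\subset M_0$ be the Verma module of the Levi subalgebra attached to the orbit of $i$. A Levi-singular vector of $V_\ell\otimes M^L$ is singular modulo higher levels. So it suffices to show that the classes of those of a given degree over $\mu$ form a summand of $V_\ell\otimes R$. By Theorem 4.4 for the Levi and the Verma flag, this follows once we know that a nonzero singular vector of $M^L\otimes\mathsf k$ has nonzero class, for any field $\mathsf k$.

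Expand such a vector in the monomials $f_1^{n_1}\cdots f_m^{n_m}$, and take the lexicographically smallest one that occurs. Let $n_j$ be its first nonzero exponent, and suppose $j<m$. By Lemma 4.1a), $E_{j+1}^{(n_j)}$ lowers the $j$-th and $(j+1)$-st exponents by a total of $n_j$. The term that lowers $n_j$ to zero has a unit coefficient, and by minimality it cannot cancel. This contradicts singularity. So a pure power of $f_m$ occurs, and its coefficient is the class, up to a unit.

*The dual lattice.* By Theorem 5.7, $\kappa(V^*)$ is dual to $\kappa(V)$. So, naturally in an $R$-algebra $R'$,
$$\operatorname{Hom}(B\otimes_RR',R'_\mu)=\operatorname{Hom}(R'_0,\kappa(V^*)\otimes_ZR'_\mu).$$
For $R'=R$, this identifies $\Gamma_\mu B^\vee$ with the $\tau_\mu$-twist of $\Gamma_{-\mu}B(V^*)$, which is projective. On either side, splitting at $\mathfrak p$ means that the base change map to $R'=\mathsf k(\mathfrak p)$ is injective. So splitting passes from $B(V^*)$ to $B^\vee$. ∎

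**Proposition 6.3.** *The functor $\kappa$ is fully faithful.*

*Proof.* By duality we need only show that $(V\otimes\mathcal O)^U\to(\Gamma_0B(V))^W$ is bijective. By (6.1) and Lemma 4.1b), it is injective and its cokernel has no $A$-torsion. So it suffices to prove surjectivity over $\mathbb K$. We use a degree count modelled on [JL].

Write $\nu_j=(\nu,\alpha_j)/d_j$. Over $\mathbb K$,
$$(V\otimes\mathcal O)^U=\bigoplus_\nu\operatorname{Hom}_U(V(\nu)\otimes V^*,V(\sigma\nu)).$$
Taking highest matrix coefficients identifies the $\nu$-th summand with the dual of $(V^*/\sum_jF_j^{\nu_j+1}V^*)_{\sigma\nu-\nu}$. This quotient has as a basis the canonical basis elements $b$ of $V^*$ with
$$\mathrm{wt}\,b=\sigma\nu-\nu,\qquad\varepsilon_j(b)\le\nu_j\ \text{ for all }j .$$
For each $b$ in $V^*_{[0]}$, let $\nu(b)$ be the smallest such $\nu$, and let $h_b$ be the invariant dual to $b$.

On the orbit of $i$, we have
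$$\nu(b)_m=\max_j\Big(\varepsilon_j(b)-\sum_{l>j}(\mathrm{wt}\,b)_l\Big).$$
The crystal of $V^*$, restricted to this orbit, is a union of products of $m$ strings. The formula computes $\varepsilon$ in their tensor product, regarded as an $\mathfrak{sl}_2$-crystal. Hence
$$\sum_b\nu(b)_m=\sum_{n\ge1}\dim V_{[n\bar\alpha_i]}=:\omega_i .$$

Projection to the top of $M_0$ maps $\operatorname{Sing}_0(V\otimes M_0)$ to a free module $V_{[0]}\otimes R$. Let $\delta_1$ be the determinant of the projections of the $h_b\mathbf m_0$. The column of $b$ involves only the $k_\eta$ with $\eta$ a weight of $V(\nu(b))$, and its coefficient at $\eta=\nu(b)$ is dual to $b$. So, up to a monomial, $\delta_1$ is a polynomial in the $e^{-a_j}$ with nonzero constant term. Its part involving $e^{-a_i}$ alone has degree at most $\omega_i$.

The module $(\Gamma_0B(V))^W_{\mathbb K}$ is projective, hence free, over the polynomial ring $Z_{\mathbb K}$. A basis of it is also an $R_{\mathbb K}$-basis of $\operatorname{Sing}_0$. Thus $\delta_1=\delta\delta_2$, where $\delta\in Z_{\mathbb K}$ is the determinant of the $h_b$ in this basis and $\delta_2$ is the determinant of the projection.

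Let $n\ge1$, and work at a generic point of the divisor $e^{a_i}=q_i^n$. There $M_0$ contains $M_{-n\alpha_1}$, to which Lemma 4.1c) applies. This gives $\dim V_{[n\bar\alpha_i]}$ independent singular vectors of degree $0$ with zero projection. They lift by Theorem 4.4. So $\delta_2$ is divisible by
$$\prod_{n\ge1}(e^{a_i}-q_i^n)^{\dim V_{[n\bar\alpha_i]}},$$
which has degree $\omega_i$.

As a factor of $\delta_1$, the element $\delta$ is some $e^\eta$ times a polynomial in the $e^{-a_j}$ with nonzero constant term. Comparing degrees, no $e^{\eta-na_i}$ with $n>0$ occurs in $\delta$. Since $\delta$ is $W$-invariant, $s_i\eta=\eta$ for all $i$. So $\eta=0$ and $\delta$ is a nonzero constant. The $h_b$ therefore form a basis. ∎

*Proof of Theorem 3.1.* By Theorem 5.7 and Propositions 2.1, 6.2 and 6.3, $\kappa$ is a fully faithful monoidal functor $\mathrm{HC}\to\mathrm{Conv}$ with the stated ranks. A tilting module of highest weight $\lambda$ goes to an object supported on $\overline{\mathrm{Gr}}_{\bar\lambda}$ and of rank one at $\bar\lambda$. So $\kappa$ is essentially surjective by Lemma 2.7.

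In the minuscule case, the same lemma makes $\kappa(V(\lambda))$ a summand of a sum of copies of $\mathrm{Gr}_{\bar\lambda}$. It is thus given by a projective module of rank one over $\operatorname{End}(\mathrm{Gr}_{\bar\lambda})=R^{W_{\bar\lambda}}$. This ring is factorial, so the module is free. ∎

## 7. Arbitrary rings and the dual group

Let $\Bbbk$ be any commutative $A$-algebra. Define $\mathrm{Conv}_\Bbbk$ by extending scalars in the morphism groups and splitting idempotents. For $V$ tilting, $V\otimes\mathcal O$ is a union of good modules, so its invariants commute with base change. Theorem 3.1 therefore gives:

**Corollary 7.1.** *The category $\mathrm{Conv}_\Bbbk$ is monoidally equivalent to the category of summands of the $U_\Bbbk$-equivariant $\mathcal O_\Bbbk$-modules $V\otimes\mathcal O_\Bbbk$, with $V$ tilting. If $v^{1/N_0}=1$ in $\Bbbk$, these are the summands of the trivial bundles with tilting fiber on $H_\Bbbk\sigma$, equivariant under conjugation.*

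Let $H$ be simply laced and $v^{1/N_0}=1$. Taking the fiber at $\sigma$ gives a monoidal functor from $\mathrm{Conv}_\Bbbk$ to the representations of $\check G_\Bbbk=H_\Bbbk^\sigma$.

If $\sigma=1$, this functor is full and reaches every tilting module defined over $A$. If $\Bbbk$ is a field of characteristic zero, it is full for every $\sigma$, because the orbit of $\sigma$ is closed. In that case every representation of $\check G$ is a summand of an object in its image.

For $\sigma\ne1$, one cannot go back from $\check G$ to $\mathrm{Conv}$, even for generic $q$. Let $G$ be simple and not simply laced, with highest root $\theta$ and with $l$ long simple roots. The irreducible $\check G$-module of highest weight $\theta^\vee$ has weights $W\theta^\vee\cup\{0\}$, and its zero weight space has dimension $l$.

**Proposition 7.2.** *Let $\mathrm{Gr}$ be the ordinary affine Grassmannian of such a $G$, and let $\Bbbk$ be a field containing $\mathbb K$. Every object of $\mathrm{Conv}_\Bbbk$ with support $W\theta^\vee\cup\{0\}$ has rank at least $l+1$ at $0$. Hence no functor from representations of the quantum group of $\check G$ to $\mathrm{Conv}_\Bbbk$ takes weight multiplicities to ranks.*

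*Proof.* We may take $\Bbbk$ algebraically closed. The extended Dynkin diagram has $l+1$ long nodes $a$. They are the simple roots of the centralizer of some torus element $t_0$ of finite order. Choose a rational coweight $\lambda$ equal to $1$ on each of them, and put $t=t_0q^\lambda$. Then $e^a(t)=q$ for these nodes, and no root takes the value $1$ at $t$.

Let $B$ be the lattice of our object, and put
$$C=B/(\Gamma_0B+\Gamma_{\ne0}B).$$
This is a quotient of $B/\Gamma_{\ne0}B$, which is dual to the summand $\Gamma_0B^\vee$ and so is projective of rank $\dim B_0$.

A reflection exchanging two points of $W\theta^\vee$ fixes the origin, so its divisor misses $t$. Hence the reflexive modules $B/\Gamma_0B$ and $\Gamma_{\ne0}B$ split at $t$ according to $\mu\in W\theta^\vee$, and so does $C$.

Each of the $l+1$ divisors $e^a=q$ passes through $t$, and the corresponding reflections exchange $0$ with $l+1$ different points $\mu$. By admissibility, each of these points contributes a nonzero summand to $C$ at $t$. So $C$ needs at least $l+1$ generators there. ∎

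Thus, for non-simply-laced groups, the conjectures of [CK] and [Eb] cannot hold compatibly with characters if only scalars are inverted. Theorem 3.1 is the statement that replaces them.
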